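\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}

\theoremstyle{remark}
\newtheorem{Rk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\begin{document}

\title{Pell equations and accumulation of Seshadri constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
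We show that for each nonsquare positive integer $d$ there is a family of
polarized complex surfaces of degree $d$ in which $du/b$ occurs as a Seshadri
constant for every positive solution of $b^2-du^2=1$. Thus the one accumulation
point allowed by Oguiso's finiteness theorem does occur. It follows that in each
dimension at least three there is an ample line bundle on a smooth projective
variety with infinitely many different Seshadri constants. We also find
polarized surfaces over $\QQ$ with Seshadri constant $\sqrt d$ at a rational
point. For $d\equiv0,1\pmod 4$, the Seshadri constants of their reductions modulo
primes converge to $\sqrt d$ strictly from below.
\end{abstract}

\maketitle

\section{Introduction}

The Seshadri constants of a polarized surface of degree $d$ are at most
$\sqrt d$. Oguiso~\cite{Ogu} proved that in a family of such surfaces only
finitely many values lie below any given number smaller than $\sqrt d$. The set
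of values is therefore either finite or a sequence increasing to $\sqrt d$,
possibly together with its limit. In higher dimensions the set of values is known
to be finite or countable (see Remarks 2.6 and 2.7 of~\cite{RR}). These results
leave the following question open.

\begin{question}
\label{q}
Can Seshadri constants take infinitely many values
\begin{itemize}
\item[(a)] in one family of polarized surfaces, or
\item[(b)] for one ample line bundle on one smooth projective variety?
\end{itemize}
\end{question}

An example for (a) must exhibit two kinds of behaviour. The Seshadri constant
must attain the bound $\sqrt d$ very generally on some irreducible subfamily, and
special members of that subfamily must carry curves of unbounded degree which
lower it. The natural candidates for these curves come from the Pell equation.
For instance, on an abelian surface of Picard number one whose ample generator
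has nonsquare degree $d$, the Seshadri constant of that generator is $du/b$,
where $(b,u)$ is the least positive solution of $b^2-du^2=1$~\cite{Bau}. There the
curve belonging to the least solution is present throughout the family, so the
larger solutions play no role.

Whether the bound $\sqrt d$ can be attained for nonsquare $d$ was settled only
recently, by Laface and Ugaglia~\cite{LU}. Further irrational Seshadri constants
were found by Malara, Merta, Szpond and Zieli\'nski~\cite{MMSZ},
Rollenske~\cite{Rol} and Cao~\cite{Cao}. These results concern very general
surfaces or points. As for special members, Lesieutre~\cite{Les} found an
$\RR$-divisor on the blow-up of the plane at ten points which is nef for very
general points, but fails to be nef along infinitely many divisors in the
parameter space. His class is not of the form which defines a Seshadri constant.

In this note we answer both parts of Question~\ref{q} affirmatively: part (a) in
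every nonsquare degree, and part (b) in every dimension at least three. We do not
settle (b) for a single complex surface. We do obtain an arithmetic version of
that case, in which the surface and the point are fixed and the prime of reduction
varies. Along the way we find irrational Seshadri constants over $\QQ$; we know of
no earlier example over a number field.

We work with ten points of the plane, some of them collinear, and with classes
orthogonal to the canonical class. De Fernex~\cite{dF} showed that for very
general points such classes are nef as soon as they lie in the positive cone. As
in Lesieutre's example, they are obstructed by $(-2)$-curves, each of which costs
only one condition on the points. We arrange that every solution of the Pell
equation gives such a curve. A double cover then turns the line through the
collinear points into the exceptional curve of a smooth point. Related passages
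between quotients and covers appear in~\cite{LU} and~\cite{Rol}. To descend to
$\QQ$, we identify the special surfaces in a $p$-adic disc with periodic points of
a product of two involutions, and we bound the periods by Skolem's method.

\section{Conventions and statement of the main theorems}

Varieties are complex unless another field is named. Curves are integral. Over a
field which is not algebraically closed, nefness and Seshadri constants are
computed over an algebraic closure. A \emph{$(-2)$-curve} is a smooth rational
curve of self-intersection $-2$.

\begin{Def}
For an ample line bundle $H$ on a smooth projective variety $Y$ and a point
$x\in Y$, the \emph{Seshadri constant} is
\[
\eps(H,x):=\inf_{C\ni x}\frac{H\cdot C}{\mult_xC}.
\]
Equivalently, it is the largest $s$ for which $H-sE$ is nef on the blow-up of $Y$
at $x$, where $E$ is the exceptional divisor.
\end{Def}

Throughout, $d$ is a positive integer which is not a square. A \emph{Pell
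solution} is a pair $(b,u)$ of positive integers with $b^2-du^2=1$. There are
infinitely many of these, and the numbers $du/b=\sqrt d\,\sqrt{1-b^{-2}}$ increase
to $\sqrt d$.

\begin{thm}
\label{main}
There are a smooth irreducible variety $U$, a smooth projective family of surfaces
$\cY\to U$, a section $w\mapsto x_w$, and a relatively ample line bundle $H$ with
$H_w^2=d$, such that
\begin{itemize}
\item[(a)] $\eps(H_w,x_w)=\sqrt d$ for very general $w\in U$, and
\item[(b)] for every Pell solution $(b,u)$ there is a prime divisor of $U$ on a
dense open subset of which $\eps(H_w,x_w)=du/b$.
\end{itemize}
\end{thm}

In particular, the function $w\mapsto\eps(H_w,x_w)$ is not constant on any
nonempty Zariski open set.

\begin{thm}
\label{fixed}
For every $n\geq3$ there are a smooth projective variety $X$ of dimension $n$ and
an ample line bundle $M$ on $X$ for which the set $\{\eps(M,x):x\in X\}$ is
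infinite.
\end{thm}

\begin{thm}
\label{arith}
There are a smooth projective surface $Y$ over $\QQ$, an ample line bundle $H$ on
$Y$ with $H^2=d$, and a point $x\in Y(\QQ)$ with $\eps(H,x)=\sqrt d$. If
$d\equiv0$ or $1\pmod4$, they may be chosen so that their reductions modulo
primes $q$ satisfy
\[
\eps(H_q,x_q)<\sqrt d\quad\text{for all but finitely many $q$},
\qquad\lim_{q\to\infty}\eps(H_q,x_q)=\sqrt d .
\]
\end{thm}

\section{Some lemmata on ten points in the plane}

Let $N$ be the Picard lattice of the blow-up of $\PP^2$ at ten distinct points
$p_1,\dots,p_{10}$, with its usual basis $h,e_1,\dots,e_{10}$. Put
$K:=-3h+\sum e_i$ and $\Lambda:=K^\perp\subset N$. Since $K^2=-1$, the classes
\[
f_j:=e_j-K\quad(1\leq j\leq10),\qquad
R_i:=h-e_1-e_{2i}-e_{2i+1}\quad(1\leq i\leq3)
\]
lie in $\Lambda$. We have $f_j^2=0$ and $R_i^2=-2$, while $f_i\cdot f_j=1$ and
$R_i\cdot R_j=0$ for $i\neq j$.

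\begin{Def}
If $4\mid d$, set $k:=1$, $\delta:=0$, $a:=d/4$ and $\lambda:=f_9+af_{10}$.
Otherwise, let $k\in\{1,2,3\}$ be the residue of $d$ modulo $4$, and set
$\delta:=1$, $a:=(d-k)/4$ and $\lambda:=f_1+af_{10}$. From now on the index of
$R_i$ runs from $1$ to $k$. We put $R:=R_1$ and
\[
\Lambda_0:=\bigoplus\ZZ R_i,\qquad
L:=\lambda+\frac\delta2\sum R_i,\qquad
D:=L-\frac{\sqrt d}2R .
\]
The \emph{Pell class} of a Pell solution $(b,u)$ is $\alpha:=2uL-bR$.
\end{Def}

From $\lambda^2=2a$ and $\lambda\cdot R_i=\delta$ we get $L\cdot R_i=0$,
$L^2=d/2$ and $D^2=0$. Both $L$ and $D$ are orthogonal to $K$ and have positive
degree on $h$. The classes $2L$ and $\alpha$ lie in $\Lambda$, and
\begin{equation}
\label{pell}
\alpha^2=-2,\qquad\alpha\cdot R=2b,\qquad\alpha\cdot L=du,\qquad
\alpha\cdot D=du-b\sqrt d<0 .
\end{equation}
The group $\Lambda/\Lambda_0$ is free because $R_i\cdot f_{2j}$ is $1$ for $i=j$
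and $0$ otherwise. The image of $\lambda$ in it is primitive because
$\lambda\cdot f_{10}=1$ and $R_i\cdot f_{10}=0$.

\begin{Def}
Let $T$ be the space of tuples $t=(p_1,\dots,p_{10})$ of distinct points such
that, for each $i\leq k$, the points $p_1,p_{2i},p_{2i+1}$ lie on a line
containing none of the other seven. Let $S_t$ be the blow-up at $t$. On it the
$R_i$ are the classes of disjoint $(-2)$-curves, which we denote by the same
letters. We call $t$ \emph{good} if $L\cdot C>0$ for every curve $C\subset S_t$
other than the $R_i$. For good $t$ we put
\[
\eta(t):=\max\{s: L-\tfrac s2R\text{ is nef on }S_t\}.
\]
\end{Def}

Choosing the points one at a time shows that $T$ is smooth over $\ZZ$ with
geometrically irreducible fibres, and that $T(\QQ)$ is dense in $T(\QQ_p)$ for
every prime $p$. For each class in $N$, the locus in $T$ where it is effective is
closed and defined over $\QQ$. Note that $\eta(t)\leq\sqrt d$, with equality
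exactly when $D$ is nef on $S_t$.

\begin{lem}
\label{good}
The good points form an open subset $T^0\subseteq T$ defined over $\QQ$. There is
an even integer $n_0>0$ for which $A:=n_0L-\sum R_i$ is ample on $S_t$ for all
$t\in T^0$.
\end{lem}
\begin{proof}
If $nL-\sum R_i$ is ample for some $n>0$, then $t$ is good. Conversely, let $t$ be
good. For large $n$ the class $nL-\sum R_i$ is big, so it has nonpositive degree
on only finitely many curves, and none of these is an $R_i$. Increasing $n$ makes
it ample by Nakai's criterion. Thus $T^0$ is the increasing union of the open sets
on which $nL-\sum R_i$ is ample, and this union stabilizes.
\end{proof}

We shall compare $S_t$ with surfaces whose ten points lie on a smooth cubic
$\Gamma$; see~\cite{Har} for the general theory of these. Take a flex as the
origin of $\Gamma$ and define
\[
\rho:\Lambda\to\Gamma(\CC),\qquad
\rho\Bigl(nh-\sum m_ie_i\Bigr):=\sum m_ip_i .
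\]
A class in $\Lambda$ restricts trivially to $\Gamma$ exactly when it lies in
$\ker\rho$. We also write $\Gamma$ for the strict transform, whose class is $-K$.

\begin{lem}
\label{cubic}
Suppose that the ten points lie on $\Gamma$. Let $M\in\Lambda\otimes\RR$ satisfy
$M^2\geq0$ and $M\cdot h>0$. Let $C$ be a curve which is neither $\Gamma$ nor a
$(-2)$-curve with class in $\ker\rho$. Then $M\cdot C\geq0$, and the inequality is
strict if $M^2>0$.
\end{lem}
\begin{proof}
If $C^2\geq0$, apply the Hodge index theorem. Otherwise, since $K\cdot C\leq0$,
adjunction shows that $C$ is a $(-1)$-curve or a $(-2)$-curve. A $(-2)$-curve is
disjoint from $\Gamma$, so its class lies in $\ker\rho$. For a $(-1)$-curve we have
$(C-K)^2=0$ and $(C-K)\cdot h>0$, so the Hodge index theorem applies to
$M\cdot C=M\cdot(C-K)$.
\end{proof}

\begin{lem}
\label{generic}
The class $D$ is nef on $S_t$ for a very general $t\in T$ whose points lie on
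$\Gamma$. It is also nef for every $t\in T$ which is generic over $\QQ$.
\end{lem}
\begin{proof}
The points of $T$ supported on $\Gamma$ form an open subset of $\Gamma^{10-k}$,
since the only conditions are $p_{2i+1}=-p_1-p_{2i}$ for $i\leq k$. For a very
general such point, $\ker\rho=\Lambda_0$. The only elements of $\Lambda_0$ of
square $-2$ are the $\pm R_i$. As $D\cdot R_i\geq0$ and $D\cdot\Gamma=0$,
Lemma~\ref{cubic} shows that $D$ is nef. A class which is effective at a generic
point of $T$ is effective everywhere, which gives the second assertion.
\end{proof}

\begin{lem}
\label{special}
For each Pell class $\alpha$ there is a point $t_0\in T$ supported on $\Gamma$ with
the following properties.
\begin{itemize}
\item[(a)] $L$ is nef on $S_{t_0}$, and the curves of $L$-degree zero are $\Gamma$
and the $R_i$.
\item[(b)] $\alpha$ is the class of a $(-2)$-curve on $S_{t_0}$.
\item[(c)] $h^0(S_{t_0},nf_{10})=1$ for all $n\geq1$.
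\end{itemize}
\end{lem}
\begin{proof}
Put $\Lambda_1:=\Lambda_0+\ZZ\alpha$. Since $\alpha\equiv2u\lambda$ modulo
$\Lambda_0$, we have $\Lambda/\Lambda_1\cong\ZZ/2u\ZZ\oplus\ZZ^{9-k}$. Hence there
is a homomorphism $\rho:\Lambda\to\Gamma(\CC)$ with kernel $\Lambda_1$. The map
$\Lambda\to\ZZ^{10}$ recording the $m_i$ is injective and $\Gamma(\CC)$ is
divisible, so $\rho$ comes from ten points of $\Gamma$. Every element of
$\Lambda_1$ has the form
\begin{equation}
\label{form}
2ujL-\sum c_iR_i\qquad(j,c_i\in\ZZ),
\end{equation}
and its coefficient of $e_8$ is $-2uj(1+a)$. So $\Lambda_1$ contains no difference
of two distinct $e_i$, and the ten points are distinct. They define a point
$t_0\in T$.

Let $C$ be a $(-2)$-curve other than the $R_i$, and write its class as
in~\eqref{form}. Then $2c_i=C\cdot R_i\geq0$, and $C\cdot h\geq0$ forces $j\geq1$.
Thus $L\cdot C=duj>0$, and (a) follows from Lemma~\ref{cubic}.

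By (a), neither $-\alpha$ nor $K-\alpha$ is effective. Serre duality gives
$H^2(\alpha+K)=H^2(\alpha)=0$. From the sequence
$0\to\cO(\alpha+K)\to\cO(\alpha)\to\cO_\Gamma\to0$ we obtain $h^1(\alpha)\geq1$.
Since $\chi(\alpha)=0$, the class $\alpha$ is effective. By~\eqref{pell}, some
component $C$ of a member of $|\alpha|$ has $D\cdot C<0$. By Lemma~\ref{cubic} it
is a $(-2)$-curve other than the $R_i$. Writing it as in~\eqref{form}, we find
$j=1$ because $L\cdot C\leq L\cdot\alpha$. Now $C^2=-2$ says that
$\sum c_i^2=b^2$, and $D\cdot C<0$ says that $c_1>u\sqrt d=\sqrt{b^2-1}$. So
$c_1=b$, the other $c_i$ vanish, and $C$ has class $\alpha$. This proves (b).

The class~\eqref{form} has degree $2uj$ on $f_{10}$, and $\Lambda_0$ is negative
definite. Hence no nonzero multiple of the isotropic class $f_{10}$ lies in
$\Lambda_1$. It follows that every plane curve of degree $3n$ with multiplicity at
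least $n$ at $p_1,\dots,p_9$ contains $\Gamma$. Induction on $n$ gives (c).
\end{proof}

The point $t_0$ is not good, because of $\Gamma$. We now deform it so that the
cubic disappears and the curve of class $\alpha$ survives.

\begin{prop}
\label{divisors}
For each Pell solution $(b,u)$ there is a prime divisor $Z\subset T$ whose general
point $t$ is good and satisfies $\eta(t)=du/b$.
\end{prop}
\begin{proof}
Let $\alpha=nh-\sum m_ie_i$ be the Pell class, and take $t_0$ from
Lemma~\ref{special}. All the $m_i$ are nonnegative. Since $\chi(\alpha)=0$, the
matrix imposing multiplicities $m_i$ on forms of degree $n$ is square. Its
determinant vanishes at $t_0$. By Lemma~\ref{generic} and~\eqref{pell}, it does
not vanish identically on $T$. Let $Z$ be a component of its zero locus through
$t_0$. Since $|\alpha|$ consists of a single smooth irreducible curve at $t_0$, the
same is true at a general point of $Z$.

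For $t$ near $t_0$ there is a unique cubic $\Gamma_t$ through $p_1,\dots,p_9$, and
it is smooth. As $p_{10}$ moves freely, the condition $p_{10}\in\Gamma_t$ defines
a smooth hypersurface near $t_0$. If $Z$ were contained in this hypersurface, the
two would coincide near $t_0$. Then $Z$ would contain all points of $T$ supported
on $\Gamma$, contrary to Lemma~\ref{generic}. So $p_{10}\notin\Gamma_t$ for general
$t\in Z$.

Let $t\in Z$ be very general, and suppose that a curve $C\subset S_t$ other than
the $R_i$ has $L\cdot C\leq0$. Its class is effective at $t_0$. By
Lemma~\ref{special}(a) it equals $-mK+\sum c_iR_i$ with $m,c_i\geq0$. From
$C\cdot R_i\geq0$ we get $c_i=0$. Thus $C$ comes from a plane curve of degree $3m$
with multiplicity $m\geq1$ at all ten points. By Lemma~\ref{special}(c) and
semicontinuity, this plane curve is $m\Gamma_t$. This contradicts
$p_{10}\notin\Gamma_t$. Hence $t$ is good, and so is the general point of $Z$.

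Finally, we have
\[
L-\frac{du}{2b}R=\frac1{2u}\alpha+\frac1{2ub}R .
\]
This class has degree zero on $\alpha$ and positive degree on $R$. It is therefore
nef whenever $\alpha$ is the class of a curve. As $\alpha\cdot R>0$, no larger
multiple of $R$ can be subtracted from $L$.
\end{proof}

\section{Double covers}

In this section we realize $\eta(t)$ as a Seshadri constant and deduce
Theorems~\ref{main} and~\ref{fixed}.

\begin{prop}
\label{cover}
There are an open subset $U$ of a vector bundle over $T^0$ which surjects onto
$T^0$, a smooth projective family of surfaces $\cY\to U$, a section $x$, and a
relatively ample line bundle $H$, all defined over $\QQ$, such that $H_w^2=d$ and
$\eps(H_w,x_w)=\eta(t)$ whenever $w$ lies over $t$.
\end{prop}
\begin{proof}
For a large integer $m$ put $M:=2mL-e_1\in N$ and $B:=2M-\sum R_i$. Then
$B\cdot R_i=0$. Set $J:=B-K=4mL+F$, where $F$ does not depend on $m$. With $A$ as
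in Lemma~\ref{good}, choose $c>0$ so that $cA+F$ is ample on $S_t$ for all
$t\in T^0$. Then
\[
J=(cA+F)+c\sum R_i+(4m-cn_0)L .
\]
So we may fix one $m$ for which $J^2\geq5$ and $J$ has degree at least $2$ on
every curve other than the $R_i$, for all $t\in T^0$. On the $R_i$ it has degree
zero.

By Reider's theorem~\cite{Rei}, a base point of $|K+J|$ would lie on an effective
divisor $G$ with $(J\cdot G,G^2)$ equal to $(0,-1)$ or $(1,0)$. The second case is
impossible. In the first case $G\in\Lambda_0$, so $G^2$ is even, which is also
impossible. Hence $|B|$ is free, and its general member is smooth and disjoint
from the $R_i$. By Kawamata--Viehweg vanishing, the spaces $H^0(S_t,B)$ form a
vector bundle over $T^0$. Let $U$ be the open set of sections whose divisor is
smooth and disjoint from the $R_i$.

A point $w\in U$ determines a smooth divisor $B_w+\sum R_i$ of class $2M$, and so
a smooth double cover $\pi:\widetilde Y_w\to S_t$ branched along it. We have
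$\pi^*R_i=2E_i$, where the $E_i$ are disjoint $(-1)$-curves. Let $Y_w$ be obtained
by blowing them down, and let $x_w$ be the image of $E_1$. The class
\[
\pi^*L=\pi^*\lambda+\delta\sum E_i
\]
is integral and has degree zero on each $E_i$. It therefore descends to a line
bundle $H_w$ on $Y_w$, with $H_w^2=2L^2=d$. Since $t$ is good, $H_w$ is ample by
Nakai's criterion. These constructions can be carried out in families over $U$:
the tautological section defines the cover, and the $E_i$ form smooth families of
$(-1)$-curves, which may be blown down simultaneously.

The surface $\widetilde Y_w$ dominates the blow-up of $Y_w$ at $x_w$, and there
$H_w-sE_1$ pulls back to $\pi^*(L-\frac s2R)$. A class is nef if and only if its
pull-back under a surjective morphism is nef. Hence $\eps(H_w,x_w)=\eta(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{divisors}, $T^0$ is not empty. Take the family of
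Proposition~\ref{cover}. Part (a) follows from Lemma~\ref{generic}. For part (b),
take the preimages in $U$ of the divisors of Proposition~\ref{divisors}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fixed}]
Take a very general complete intersection curve $V$ in a smooth projective
compactification of $U$, and put $V^0:=V\cap U$. This curve meets the closure of
each divisor in Theorem~\ref{main}(b), and it avoids any prescribed countable
collection of subvarieties of codimension two. So $\eps(H_w,x_w)$ takes all the
values $du/b$ on $V^0$.

Embed $\cY|_{V^0}$ in $\PP^r\times V$ by a power of $H$, take the closure, and
resolve its singularities by blow-ups over $V\smallsetminus V^0$. This gives a
smooth projective threefold $X_3\to V$ with an ample line bundle $M_0$ whose
restriction to $Y_w$ is $eH_w$ for all $w\in V^0$. Here $e$ is a fixed positive
integer.

Let $X:=X_3\times\PP^{n-3}$, and fix an integer $c\geq e\sqrt d$. Let $M$ be the
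sum of the pull-backs of $M_0$, of a divisor of degree $c$ on $V$, and of
$\cO_{\PP^{n-3}}(c)$. Consider a curve $C$ through a point $x=(x_w,y)$. If $C$ is
not contained in $Y_w\times\{y\}$, then it has nonconstant image in $V$ or in
$\PP^{n-3}$. Intersecting it with the fibre over $w$, or with the preimage of a
general hyperplane through $y$, gives $M\cdot C\geq c\mult_xC$. Since
$e\,\eps(H_w,x_w)\leq c$, we conclude that $\eps(M,x)=e\,\eps(H_w,x_w)$.
\end{proof}

\section{Some $p$-adic dynamics}

Let $p$ be an odd prime. Let $S_0$ be the blow-up of $\PP^2_{\FF_p}$ at ten
distinct rational points, four of which are in general position. The groups $H^0$
and $H^2$ of its tangent sheaf vanish, as do $H^1(\cO)$ and $H^2(\cO)$. So $S_0$
has a projective universal deformation $\cX$ over
$\cA=\ZZ_p[[z_1,\dots,z_{12}]]$, and every line bundle on $S_0$ extends uniquely to
$\cX$.

Let $\Delta=(p\ZZ_p)^{12}$ be the set of $\ZZ_p$-points of $\Spec\cA$. For
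$\tau\in\Delta$, let $X_\tau$ be the geometric generic fibre of the corresponding
lift $\cX_\tau$. We identify its Picard group with $N$. For a class $C$ of square
$-2$, write $s_C(M):=M+(M\cdot C)C$.

The next lemma is a mixed characteristic form of the elementary modification of
Burns and Rapoport~\cite{BR}. We construct the flop by the method of
Koll\'ar~\cite{Kol}.

\begin{lem}
\label{flop}
Let $C\subset S_0$ be a $(-2)$-curve whose class is not effective on some
$X_\tau$. Then there is a $\ZZ_p$-automorphism $\sigma_C$ of $\cA$ with
$\sigma_C^2=1$ such that the following hold for every $\tau\in\Delta$.
\begin{itemize}
\item[(a)] If $X_\tau$ has a $(-2)$-curve of class $C$, then $\sigma_C\tau=\tau$.
\item[(b)] Otherwise, there is an isomorphism $X_\tau\cong X_{\sigma_C\tau}$
inducing $s_C$ on $N$.
\end{itemize}
\end{lem}
\begin{proof}
Let $G_0$ be ample on $S_0$, and put $G:=2G_0+(G_0\cdot C)C$. By~\cite{Art}, $C$
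contracts to an ordinary double point $o$ of a projective surface $\bar S_0$, and
$G$ descends to an ample class there. Large multiples of $G$ have no higher
cohomology. They therefore define a morphism $\kappa:\cX\to\bar\cX$ to a normal
scheme which is flat over $\cA$ and has special fibre $\bar S_0$. The formation of
$\kappa$ commutes with base change.

A curve in a geometric fibre which is contracted by $\kappa$ specializes to a
multiple of $C$. By adjunction it is a $(-2)$-curve of class $C$. So on each fibre
$\kappa$ either is an isomorphism or contracts one such curve. By our hypothesis
it is an isomorphism on the generic fibre. Its exceptional locus thus has
codimension at least two.

Since $p$ is odd, the completed local ring of $\bar\cX$ at $o$ has the form
\[
\cA[[x,y,z]]/(z^2-Q(x,y)-f),
\]
where $Q$ is a nondegenerate quadratic form and $f\in\cA$. The involution
$\iota:z\mapsto-z$ has the factorial ring $\cA[[x,y]]$ as its ring of invariants.
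Hence it acts by $-1$ on the divisor class group.

Let $\bar G_0$ be the Weil divisor class on $\bar\cX$ corresponding to $G_0$, so
that $\cX=\Proj\bigoplus_{n\geq0}\cO(n\bar G_0)$. Put
$\cX^+:=\Proj\bigoplus_{n\geq0}\cO(-n\bar G_0)$. Over the completion at $o$, the
involution $\iota$ identifies the two graded algebras. Every point at which
$\bar G_0$ is not Cartier specializes to $o$. It follows that the second algebra
is finitely generated, that $\cX^+$ is smooth and projective over $\cA$, and that
its fibres are the minimal resolutions of those of $\bar\cX$.

In particular $\cX^+$ is a deformation of $S_0$, so $\cX^+\cong\sigma_C^*\cX$ for a
unique endomorphism $\sigma_C$ of $\Spec\cA$ fixing the closed point. Repeating
the construction returns $\cX$, and so $\sigma_C^2=1$.

Let $M$ be a line bundle on $\cX$. On $S_0$, its strict transform to $\cX^+$ agrees
with $M$ away from $C$. It has the opposite degree on $C$, because $\iota$ acts by
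$-1$. So its class is $s_C(M)$. This proves (b), since in that case the generic
fibres of $\cX_\tau$, $\bar\cX_\tau$ and $\cX^+_\tau$ coincide.

In case (a), the exceptional curve on the generic fibre extends to a Cartier
divisor $\mathcal C\subset\cX_\tau$ with special fibre $C$, and $-\mathcal C$ is
ample over $\bar\cX_\tau$. Thus
$\cX_\tau=\Proj\bigoplus_{n\geq0}\kappa_*\cO(-n\mathcal C)$. The ideals occurring
here depend only on $\bar\cX_\tau$ and on the valuation defined by the exceptional
curve of the minimal resolution of its generic fibre. The same description applies
to $\cX^+_\tau$. So $\cX_\tau$ and $\cX^+_\tau$ are isomorphic lifts of $S_0$, and
$\sigma_C\tau=\tau$.
\end{proof}

\begin{lem}
\label{period}
For every $\ZZ_p$-automorphism $\gamma$ of $\cA$ there is an integer $m\geq1$ such
that $\gamma^m$ fixes every periodic point of $\gamma$ in $\Delta$.
\end{lem}
\begin{proof}
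In the coordinates $z_i/p$, the map $\gamma$ is given by power series over $\ZZ_p$
whose coefficients tend to zero. Modulo $p$ it is an invertible affine map, so
some $\gamma^m$ is congruent to the identity. Poonen's interpolation
theorem~\cite{Poo} states that, for such a map and $p\geq3$, the iterate
$\gamma^{mn}(\tau)$ is given by power series in $n$ which converge on $\ZZ_p$. If
$\tau$ is periodic, these series take the value $\tau$ infinitely often. By
Strassman's theorem they are then constant.
\end{proof}

\section{Surfaces over the rational numbers}

In this section we prove Theorem~\ref{arith}. Fix a Pell solution $(b,u)$ with
Pell class $\alpha$. Put $\theta:=\log(b+u\sqrt d)$ and
$D':=L+\frac{\sqrt d}2R$. For real $\varphi$ define
\[
\ell(\varphi):=\frac{e^\varphi D+e^{-\varphi}D'}2,\qquad
v(\varphi):=\frac{e^\varphi D-e^{-\varphi}D'}{\sqrt d}.
\]
Then $\ell(0)=L$, $v(0)=-R$ and $v(\theta)=\alpha$. Moreover,
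\begin{equation}
\label{signs}
D\cdot v(\varphi)=-\sqrt d\,e^{-\varphi},\qquad
L\cdot v(\varphi)=\sqrt d\,\sinh\varphi .
\end{equation}
The reflection $s_R$ exchanges $D$ and $D'$, while $s_\alpha$ exchanges
$e^\theta D$ and $e^{-\theta}D'$. Hence the isometry $g:=s_\alpha s_R$ of $N$,
which fixes $K$, satisfies
\[
g\,\ell(\varphi)=\ell(\varphi+2\theta),\qquad g\,v(\varphi)=v(\varphi+2\theta).
\]

\begin{prop}
\label{rational}
There is a point $t\in T^0(\QQ)$ for which $D$ is nef on $S_t$.
\end{prop}
\begin{proof}
Consider the points of $T$ at which $\alpha$ is the class of a $(-2)$-curve and
some four of the $p_i$ are in general position. They form a constructible set
defined over $\QQ$, which is nonempty by Lemma~\ref{special}. Choose a point of it
over a number field, and reduce modulo a large prime $p$ which splits completely.
We obtain $\bar t\in T(\FF_p)$ such that $S_0:=S_{\bar t}$ is as in the previous
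section and carries $(-2)$-curves of classes $R$ and $\alpha$. The class
$2uL=\alpha+bR$ is nonnegative on both curves. So $L$ is nef on $S_0$, and hence on
every $X_\tau$.

Each $t\in T(\ZZ_p)$ reducing to $\bar t$ determines a point $\tau(t)\in\Delta$,
which depends continuously on $t$. By the Baire category theorem, some such point
$t^*$ is generic over $\QQ$. It is good, and $D$ is nef on $X_{\tau(t^*)}$ by
Lemma~\ref{generic}. In particular $\alpha$ is not effective there. We may also
lift the ten points so that $p_1,p_2,p_3$ are not collinear, and then $R$ is not
effective. Thus Lemma~\ref{flop} provides involutions $\sigma_\alpha$ and
$\sigma_R$. Put $\gamma:=\sigma_R\sigma_\alpha$.

We claim that \emph{if $X_\tau$ has a $(-2)$-curve of class $R$, then $D$ is nef on
$X_\tau$ if and only if $\tau$ is not periodic under $\gamma$.}

Let $C_0,C_1,C_2,\dots$ be the sequence $\alpha,R,\alpha,\dots$. Put
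$\tau_0:=\tau$ and $\tau_{j+1}:=\sigma_{C_j}\tau_j$, so that
$\tau_{2n}=\gamma^n\tau$. Put $w_j:=s_{C_0}\cdots s_{C_{j-1}}$. Then $w_{2n}=g^n$
and $w_jC_j=v((j+1)\theta)$. Call $j$ a \emph{return} if $X_{\tau_j}$ has a
$(-2)$-curve of class $C_j$. If there is no return before $j$, then
Lemma~\ref{flop}(b) gives an isomorphism $X_{\tau_j}\cong X_\tau$ carrying each
class $M$ to $w_jM$.

Suppose that there is a return, and let $j$ be the first one. Then
$v((j+1)\theta)$ is effective on $X_\tau$, so $D$ is not nef by~\eqref{signs}. By
Lemma~\ref{flop}(a), $\sigma_{C_j}$ fixes $\tau_j$. This means that
$(\sigma_\alpha\sigma_R)^j\sigma_\alpha$ fixes $\tau$. Since $\sigma_R$ also fixes
$\tau$, so does $(\sigma_\alpha\sigma_R)^{j+1}=\gamma^{-j-1}$. Thus $\tau$ is
periodic.

Suppose instead that there is no return. As $L$ is nef on each $X_{\tau_{2n}}$, the
classes $g^nL=\ell(2n\theta)$ are nef on $X_\tau$. Their rays converge to that of
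$D$, so $D$ is nef. If $\tau_{2n}=\tau$ for some $n\geq1$, then
$g^nR=-v(2n\theta)$ is effective on $X_\tau$. By~\eqref{signs} this contradicts
the nefness of $L$. Thus $\tau$ is not periodic, and the claim is proved.

Take $m$ from Lemma~\ref{period}. By the claim,
$\gamma^m\tau(t^*)\neq\tau(t^*)$. This inequality persists, as does goodness, for
all $t\in T(\ZZ_p)$ close enough to $t^*$. Choose such a $t$ in $T(\QQ)$. Then
$\tau(t)$ is not periodic, and $D$ is nef on $S_t$ by the claim.
\end{proof}

Over a finite field the situation is the opposite.

\begin{prop}
\label{finite}
Suppose that $k=1$. Let $t\in T(\FF_q)$ be a point for which $A=n_0L-R$ is ample on
$S_t$. Then $D$ is not nef on $S_t$.
\end{prop}
\begin{proof}
Suppose that $D$ is nef. The class $A$ is a positive multiple of $\ell(\psi)$ for
some $\psi$. For $n\geq1$ the class $g^nA$ is therefore a positive combination of
$A$ and $D$, and so is ample.

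On a rational surface in any characteristic, $K+4A'$ is very ample for every ample
divisor $A'$, by Shepherd-Barron's extension of Reider's theorem~\cite{SB}. So the
classes $B_n:=K+4g^nA$ are very ample. Since $g$ is an isometry fixing $K$, the
pairs $(B_n,B_{n+1})$ embed $S_t$ over $\FF_q$ in a fixed product
$\PP^r\times\PP^r$, all with the same Hilbert polynomial.

The Hilbert scheme has finitely many $\FF_q$-points, so two of these embeddings
have the same image. Hence there are $i<j$ and an automorphism $\phi$ of $S_t$ with
$\phi^*B_i=B_j$ and $\phi^*B_{i+1}=B_{j+1}$. As $\phi^*K=K$, it follows that
$\phi^*$ agrees with $g^{j-i}$ on the plane spanned by $L$ and $R$. Then
$\phi^*R=-v(2(j-i)\theta)$ is effective. By~\eqref{signs} it has negative degree on
the nef class $L$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{arith}]
Take $t$ from Proposition~\ref{rational}. The fibre of $U$ over $t$ is a nonempty
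open subset of a vector space over $\QQ$, so it has a rational point $w$. By
Proposition~\ref{cover}, the triple $(Y,H,x):=(Y_w,H_w,x_w)$ has
$\eps(H,x)=\sqrt d$.

Now let $d\equiv0$ or $1\pmod4$, so that $k=1$. For all but finitely many primes
$q$, the double cover, the blow-down and the ampleness of $A$ persist modulo $q$.
For these $q$, the last step of the proof of Proposition~\ref{cover} and
Proposition~\ref{finite} give $\eps(H_q,x_q)<\sqrt d$.

On the other hand, let $s$ be rational with $0<s<\sqrt d$. Then $H-sE$ is ample on
the blow-up of $Y$ at $x$, and it remains ample modulo all but finitely many
primes. Hence $\eps(H_q,x_q)\to\sqrt d$.
\end{proof}

\section{Concluding remarks}

We close with an example and with the cases which our argument does not reach.

\begin{example}
Let $d=8$. Then $p_1,p_2,p_3$ are collinear, $R=h-e_1-e_2-e_3$, and
\[
L=9h-3(e_1+\dots+e_8)-2e_9-e_{10}.
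\]
The first Pell solution is $(3,1)$. Its class is
\[
\alpha=15h-3(e_1+e_2+e_3)-6(e_4+\dots+e_8)-4e_9-2e_{10},
\]
and a plane curve of degree $15$ with these multiplicities lowers the Seshadri
constant from $\sqrt8$ to $8/3$. The next solutions, $(17,6)$ and $(99,35)$, give
the values $48/17$ and $280/99$ along other divisors of the same family.
\end{example}

\begin{Rk}
The hypothesis that $d$ is not a square is essential to the construction. If
Seshadri constants accumulated in a complex family of square degree $d$, then
nefness of the line bundle $H-\sqrt d\,E$ would fail to be a Zariski open
condition. We do not know whether nefness of line bundles can fail to be open in
characteristic zero.
\end{Rk}

\begin{Rk}
Question~\ref{q}(b) remains open for a single complex surface. In our examples
$x_w$ is an isolated fixed point of the covering involution of $Y_w$, so it cannot
be moved on a fixed surface while keeping that symmetry. Similarly, the infinitely
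many values in Theorem~\ref{fixed} are found along a proper subvariety. We do not
know whether, on a fixed variety, the points where the Seshadri constant is smaller
than its very general value can be Zariski dense.
\end{Rk}

\begin{thebibliography}{99}
\bibitem{Art} Michael Artin, Some numerical criteria for contractability of curves
on algebraic surfaces, \emph{Amer. J. Math.} {\bf 84} (1962), 485--496.
\bibitem{Bau} Thomas Bauer, Seshadri constants on algebraic surfaces,
\emph{Math. Ann.} {\bf 313} (1999), 547--583.
\bibitem{BR} Dan Burns and Michael Rapoport, On the Torelli problem for
k\"ahlerian K3 surfaces, \emph{Ann. Sci. \'Ecole Norm. Sup.} (4) {\bf 8} (1975),
235--273.
\bibitem{Cao} Xiangzhi Cao, Strict Nagata inequalities on very general complete
intersection surfaces, arXiv:2612.00688.
\bibitem{dF} Tommaso de Fernex, On the Mori cone of blow-ups of the plane,
arXiv:1001.5243.
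\bibitem{Har} Brian Harbourne, Blowings-up of $\PP^2$ and their blowings-down,
\emph{Duke Math. J.} {\bf 52} (1985), 129--148.
\bibitem{Kol} J\'anos Koll\'ar, Flops, \emph{Nagoya Math. J.} {\bf 113} (1989),
15--36.
\bibitem{LU} Antonio Laface and Luca Ugaglia, Irrational Seshadri constants from
dihedral orbits, arXiv:2609.26521.
\bibitem{Les} John Lesieutre, The diminished base locus is not always closed,
\emph{Compos. Math.} {\bf 150} (2014), 1729--1741.
\bibitem{MMSZ} Grzegorz Malara, {\L}ukasz Merta, Justyna Szpond, and Marcin
Zieli\'nski, Dihedral reflections and an infinite series of irrational Seshadri
constants, arXiv:2610.01783.
\bibitem{Ogu} Keiji Oguiso, Seshadri constants in a family of surfaces,
\emph{Math. Ann.} {\bf 323} (2002), 625--631.
\bibitem{Poo} Bjorn Poonen, $p$-adic interpolation of iterates,
\emph{Bull. Lond. Math. Soc.} {\bf 46} (2014), 525--527.
\bibitem{Rei} Igor Reider, Vector bundles of rank $2$ and linear systems on
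algebraic surfaces, \emph{Ann. of Math.} {\bf 127} (1988), 309--316.
\bibitem{RR} Joaquim Ro\'e and Julius Ross, An inequality between multipoint
Seshadri constants, arXiv:0804.1662.
\bibitem{Rol} S\"onke Rollenske, Transforming local positivity: from minimal
valuations to irrational Seshadri constants, arXiv:2611.18289.
\bibitem{SB} Nicholas I. Shepherd-Barron, Unstable vector bundles and linear
systems on surfaces in characteristic $p$, \emph{Invent. Math.} {\bf 106} (1991),
243--262.
\end{thebibliography}
\end{document}
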